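\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[textwidth=16.1cm,centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{step}{Step}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\let\div\relax
\DeclareMathOperator{\div}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\dw}{\mathfrak{d}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Cin}{C_{\rm in}}

\title{The Keller--Rubinstein--Sternberg problem for concentric wells:\\ convergence past the singularities of the interface}
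\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the parabolic Allen--Cahn system whose potential vanishes on two concentric circles. Its sharp-interface limit was known for radially symmetric solutions, and as long as the limiting system has a smooth solution. We obtain the limit for all times and in every space dimension, for well-prepared data without vortices and with arbitrary phase. The energy converges, along a subsequence, to an integral Brakke flow. No vortex is ever created. The phase converges uniformly to a H\"older continuous solution of the expected transmission problem, whatever the singularities of the interface. For concentric spheres the same holds until the limiting harmonic map heat flow ceases to be continuous. The main tool is a weak Harnack inequality, which we deduce from Huisken's monotonicity formula.
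\end{abstract}

\section*{Introduction}

The relation between the scalar Allen--Cahn equation and motion by mean curvature is understood for all times. Evans, Soner and Souganidis~\cite{ESS} proved convergence to the level-set flow, Ilmanen~\cite{Ilm} proved convergence to a Brakke flow, and Tonegawa~\cite{Ton} showed that this flow has integer multiplicity. These results rely on the comparison principle or on Modica's gradient bound~\cite{Mod}, and neither is available for general systems. For potentials with finitely many wells, Bethuel~\cite{Bet} has described the limits of planar stationary solutions, and Laux and Takasao~\cite{LT} have proved global convergence for a weakly coupled potential.

Rubinstein, Sternberg and Keller~\cite{RSK1,RSK2} considered potentials which vanish on two \emph{manifolds}. Their formal expansions predict an interface moving by mean curvature, with a harmonic map heat flow on either side. The justification of this picture is known as the Keller--Rubinstein--Sternberg problem. Minimisers were analysed by Lin, Pan and Wang~\cite{LPW}. The dynamics has been treated for the isotropic--nematic transition~\cite{FWZZ,LL}, for the matrix-valued equation~\cite{FLWZ,Wan}, and for potentials depending on the distance to the wells~\cite{Liu}. All these dynamical results are built around a given \emph{smooth} mean curvature flow, and they stop at its first singularity. Global convergence for such systems is described as open in the introduction of~\cite{LT}.

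\vskip5pt

This paper deals with the model case of two concentric spheres. Let $n,k\geq2$ and $\T^n=\R^n/\mathbb{Z}^n$. We study solutions $u_\eps:\T^n\times[0,\infty)\to\R^k$ of
\begin{equation}\label{eq:AC}
\partial_tu_\eps=\Delta u_\eps-\eps^{-2}\nabla F(u_\eps),\qquad F(u)=W(|u|).
\end{equation}
We assume that $F$ is smooth and non-negative and that, for some $0<a<b$,
\begin{equation}\label{hp:W}
\{W=0\}=\{a,b\},\qquad W''(a),\,W''(b)>0,\qquad W'\mbox{ has exactly one zero }\bar\rho\mbox{ in }(a,b).
\end{equation}
An example is $F(u)=(|u|^2-a^2)^2(|u|^2-b^2)^2$. Where $u_\eps\neq0$, we write $\rho_\eps=|u_\eps|$ for the \emph{modulus} and $\omega_\eps=u_\eps/\rho_\eps$ for the \emph{director}. The expected limit consists of a mean curvature flow $\Sigma_t$, separating the regions $\{\rho=a\}$ and $\{\rho=b\}$, and of directors $\omega^-$, $\omega^+$ in these regions such that
\begin{equation}\label{eq:formal}
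\partial_t\omega^\pm=\Delta\omega^\pm+|\nabla\omega^\pm|^2\omega^\pm\ \mbox{ off }\Sigma_t,\qquad
\omega^-=\omega^+,\quad a^2\partial_\nu\omega^-=b^2\partial_\nu\omega^+\ \mbox{ on }\Sigma_t .
\end{equation}
Bronsard and Stoth~\cite{BS} justified this limit for $k=2$ and radially symmetric solutions. Dong and Wang~\cite{DW} removed the symmetry assumption, for every $k$, on any time interval where the limiting system has a smooth solution and for data very close to a matched asymptotic expansion.

We define the energy density, the energy measure and the surface tension by
\[
e_\eps:=\frac\eps2|\nabla u_\eps|^2+\frac{W(\rho_\eps)}\eps,\qquad
\mu_{\eps,t}:=e_\eps(\cdot,t)\d x,\qquad
\sigma:=\int_a^b\sqrt{2W}.
\]
The initial data $u^0_\eps=\rho_\eps^0\omega_\eps^0$ are smooth and satisfy, for a constant $\Cin\geq1$ independent of $\eps$,
\begin{equation}\label{hp:data}
\begin{gathered}
a\leq\rho^0_\eps\leq b,\qquad \eps^2|\nabla\rho_\eps^0|^2\leq2W(\rho_\eps^0),\qquad |\nabla\omega^0_\eps|\leq\Cin,\\
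\eps^i|\nabla^iu_\eps^0|\leq\Cin\quad(i=1,2,3),\qquad \mu_{\eps,0}(B_r(x))\leq\Cin r^{n-1}\quad(x\in\R^n,\ r\leq1).
\end{gathered}
\end{equation}
The conditions on the modulus are of the type used in~\cite{Ilm}. For instance, let $q'=\sqrt{2W(q)}$ with $q(0)=\bar\rho$, and let $d$ be a smooth $1$-Lipschitz truncation of the signed distance to a smooth boundary. Then~\eqref{hp:data} holds for $u_\eps^0=q(d/\eps)\,\omega^0$, where $\omega^0:\T^n\to\mathbb{S}^{k-1}$ is \emph{any} smooth map.

\begin{theorem}\label{thm:circles}
Let $k=2$ and assume~\eqref{hp:W} and~\eqref{hp:data}. Every sequence $\eps\to0$ has a subsequence along which the following holds for every $T<\infty$.
\begin{enumerate}
\item[(i)] There are $\alpha,\gamma,C>0$ such that, for $\eps$ small, on $\T^n\times[0,T]$ we have $a-C\eps^\gamma\leq|u_\eps|\leq b$ and
\[
|\omega_\eps(x,t)-\omega_\eps(y,s)|\leq C\big(|x-y|+|t-s|^{1/2}\big)^\alpha,\qquad \int_0^T\!\!\int_{\T^n}|\nabla\omega_\eps|^2\leq C.
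\]
\item[(ii)] For every $t\in[0,T]$ we have $\mu_{\eps,t}\rightharpoonup^*\mu_t$, and $(\sigma^{-1}\mu_t)_t$ is an integral Brakke flow. Moreover, $\rho_\eps\to\rho_\star=a+(b-a)\mathbf{1}_E$ in $L^1(\T^n\times(0,T))$. The set $E$ has finite perimeter in $\T^n\times(0,T)$, and $\sigma|\nabla\mathbf{1}_E(\cdot,t)|\leq\mu_t$ for a.e.\ $t$.
\item[(iii)] On $\T^n\times[0,T]$, we have $\omega_\eps\to\omega_\star$ uniformly and $\nabla\omega_\eps\to\nabla\omega_\star$ strongly in $L^2$. With $m_\star:=\rho_\star^2$, for every $\eta\in C^1_c(\T^n\times(0,T);\R^k)$,
\begin{equation}\label{eq:weak}
\iint m_\star\left(\nabla\omega_\star:\nabla\eta-\omega_\star\cdot\partial_t\eta-|\nabla\omega_\star|^2\omega_\star\cdot\eta\right)\d x\d t=\int\omega_\star\cdot\eta\,\d(\partial_tm_\star).
\end{equation}
\end{enumerate}
\end{theorem}

The right-hand side of~\eqref{eq:weak} makes sense because $\partial_tm_\star$ is a measure and $\omega_\star$ is continuous. Where the interface is smooth and $\omega_\star$ is piecewise smooth, \eqref{eq:weak} is equivalent to~\eqref{eq:formal}.

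When $k\geq3$, one cannot expect (i) for all times and all data, since the harmonic map heat flow can blow up~\cite{CDY}. Our second result says that the argument stops only if the limiting director itself loses its continuity.

\begin{theorem}\label{thm:spheres}
Let $k\geq3$ and assume~\eqref{hp:W} and~\eqref{hp:data}. For every sequence $\eps\to0$ there are a subsequence and a time $T_\star\in(0,\infty]$ such that (i)--(iii) hold for every $T<T_\star$. If $T_\star<\infty$, then $\omega_\star$ is not uniformly continuous on $\T^n\times[0,T_\star)$. If $\omega^0_\eps\cdot\e\geq c_0>0$ for a fixed unit vector $\e$, then $T_\star=\infty$.
\end{theorem}

The strategy comes from the work of Dipasquale and Tonegawa~\cite{DT} on critical points of a planar model for ferronematics. They write the vectorial order parameter in a moving frame in which the wells are essentially fixed. They then prove, with a power rate in $\eps$, that the transversal component carries no energy, and they treat the longitudinal component as a solution of a perturbed \emph{scalar} Allen--Cahn equation. Here the frame is given by $\omega_\eps$ and the longitudinal component is $\rho_\eps$.

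In~\cite{DT}, the transversal component decays because its equation has a positive mass term. There is no such term here, since the transversal directions are tangent to the wells. Instead, the director is governed by the operator
\[
m\,\partial_t-\div(m\nabla\,\cdot\,),\qquad m=\rho_\eps^2,
\]
whose coefficient jumps across the unknown interface. The De~Giorgi--Nash theory does not apply: when the coefficient of $\partial_t$ depends on both $x$ and $t$, two-sided bounds on the coefficients do not imply H\"older estimates~\cite{CS}. Our main observation concerns Nash's argument~\cite{Nas,FS} for this operator. Its error term involves $m$ only through the derivative along parabolic dilations, and the square of this derivative is the dissipation in Huisken's monotonicity formula~\cite{Hui}. Hence the monotonicity formula for the modulus gives a H\"older estimate for the director. In turn, this estimate makes the perturbation small enough for the monotonicity formula to hold, and a continuity argument closes the loop.

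A second difference concerns integrality. The results of~\cite{NT,RS} are set in dimensions two and three and need an $L^2$ bound on the perturbation, which we do not have. We give a direct proof instead, based on Allard's strong constancy lemma~\cite{All}.

We do not claim that the limit is unique or has multiplicity one. It would be interesting to allow vortices in the initial data, and to continue the limit beyond $T_\star$ when $k\geq3$.

\subsection*{Plan of the paper}
Section~\ref{sec:prelim} collects notation and basic identities. In Section~\ref{sec:energy} we prove the monotonicity estimates under a provisional smallness assumption on the director. Section~\ref{sec:harnack} contains the Harnack inequality and removes that assumption. The theorems are proved in Section~\ref{sec:proof}.

\section{Preliminary results}\label{sec:prelim}
\setcounter{equation}{0}
\numberwithin{equation}{section}

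We usually drop the subscript $\eps$, write $W$ for $W(\rho)$, and regard functions on $\T^n$ as periodic functions on $\R^n$. The \emph{cylinder} of radius $r$ and vertex $(x_0,t_0)$ is
\[
Q_r=Q_r(x_0,t_0):=\overline{B}_r(x_0)\times[\max\{t_0-r^2,0\},\,t_0].
\]
The oscillation of a map on a set is the diameter of its image. Unless otherwise stated, $C$ and $c$ are positive constants depending only on $n$, $k$, $W$, $\Cin$ and a time horizon $T$.

\subsection{Varifolds and Brakke flows}
We refer to~\cite{Sim} for varifolds. A family $(\mu_t)_{0\leq t\leq T}$ of measures is an \emph{integral Brakke flow}~\cite{Bra} if two conditions hold. First, for a.e.\ $t$, $\mu_t$ is the weight of an integral $(n-1)$-varifold with generalised mean curvature $H$, and $H\in L^2(\mathrm{d}\mu_t\d t)$. Second, for all $t'<t''$ and all $C^2$ functions $\phi\geq0$,
\begin{equation}\label{eq:brakke}
\int\phi\d\mu_t\,\Big|_{t'}^{t''}\leq\int_{t'}^{t''}\!\!\int\left(\partial_t\phi-\phi|H|^2+\nabla\phi\cdot H\right)\d\mu_t\d t .
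\end{equation}
We shall use Allard's rectifiability theorem~\cite[Theorem~42.4]{Sim}: a varifold with locally bounded first variation, whose weight has positive density almost everywhere, is rectifiable. We also need the following form of the strong constancy lemma of~\cite{All}.

\begin{lemma}\label{lem:constancy}
Let $\theta_i$ be smooth functions on a ball $B'\subset\R^{n-1}$, bounded in $L^1$ and converging to a constant $\theta$ as distributions. Suppose that $\nabla\theta_i=\div A_i+Y_i$, where $A_i$, $Y_i$ are smooth and tend to $0$ in $L^1(B')$. Then $\theta_i\to\theta$ locally in measure.
\end{lemma}
\begin{proof}
For $\chi\in C_c^\infty(B')$ we have $\nabla(\chi\theta_i)=\div(\chi A_i)+Z_i$, with $Z_i$ bounded in $L^1$ and supported in $B'$. If $\Psi$ is the fundamental solution of the Laplacian, then $\chi\theta_i=\nabla^2\Psi*(\chi A_i)+\nabla\Psi*Z_i$. The first term tends to $0$ as a distribution, and also in measure by the weak $(1,1)$ Calder\'on--Zygmund inequality. The second is precompact in $L^1_{\rm loc}$, so it converges in $L^1_{\rm loc}$ to $\chi\theta$.
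\end{proof}

\subsection{General properties of solutions}
By the maximum principle and parabolic regularity at scale $\eps$,
\begin{equation}\label{eq:reg}
|u|\leq b,\qquad \eps|\nabla u|+\eps^2|\nabla^2u|+\eps^2|\partial_tu|\leq C .
\end{equation}
The discrepancy and the stress tensor are
\[
\xi:=\frac\eps2|\nabla u|^2-\frac W\eps,\qquad \bS_{ij}:=e\,\delta_{ij}-\eps\,\partial_iu\cdot\partial_ju .
\]
Equation~\eqref{eq:AC} gives $\div\bS=-\eps\,\partial_tu\cdot\nabla u$ and, for every test function $\phi$,
\begin{equation}\label{eq:energy}
\frac{\mathrm{d}}{\mathrm{d}t}\int\phi\,e=\int\left(e\,\partial_t\phi-\eps\phi|\partial_tu|^2-\eps\,\partial_tu\cdot(\nabla\phi\cdot\nabla)u\right).
\end{equation}
In particular, $\mu_{\eps,t}(\T^n)+\int_0^t\int_{\T^n}\eps|\partial_tu|^2\leq C$. Since $\operatorname{tr}\bS=(n-1)e-\xi$, integrating $\div(\bS\,(x-x_0))$ over $B_r=B_r(x_0)$ yields, at each fixed time,
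\begin{equation}\label{eq:static}
\frac{\mathrm{d}}{\mathrm{d}r}\left(r^{1-n}\int_{B_r}e\right)\geq-r^{-n}\int_{B_r}\xi-r^{1-n}\int_{B_r}\eps|\partial_tu||\nabla u| .
\end{equation}
Given a point $(x_0,t_0)$, for $t<t_0$ we set
\[
\tau:=t_0-t,\quad G:=(4\pi\tau)^{-n/2}\exp\Big(-\frac{|x-x_0|^2}{4\tau}\Big),\quad \X:=\nabla\log G=-\frac{x-x_0}{2\tau},\quad \D:=\partial_t+\X\cdot\nabla .
\]
The following diffuse form of Huisken's formula holds for any gradient system (cf.~\cite{Str,Ilm}):
\begin{equation}\label{eq:huisken}
\frac{\mathrm{d}}{\mathrm{d}t}\int_{\R^n}\sqrt\tau\,G\,e=-\int_{\R^n}\eps\sqrt\tau\,G\,|\D u|^2+\frac1{2\sqrt\tau}\int_{\R^n}G\,\xi .
\end{equation}

\subsection{Decomposition of $u$ into modulus and director}
Where $u\neq0$, let $m:=\rho^2$ and $\cL\psi:=m\,\partial_t\psi-\div(m\nabla\psi)$. Then $|\nabla u|^2=|\nabla\rho|^2+m|\nabla\omega|^2$, and~\eqref{eq:AC} becomes
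\begin{align}
\partial_t\rho-\Delta\rho+\eps^{-2}W'(\rho)&=-\rho|\nabla\omega|^2,\label{eq:rho}\\
\cL\omega&=m|\nabla\omega|^2\omega.\label{eq:omega}
\end{align}
Let $\dw:=\dist(\rho,\{a,b\})$, and fix $s_0\in(0,a/2)$ such that $W''>0$ where $\dw\leq2s_0$. For $\rho\in[a-s_0,b]$ we have $c\,\dw^2\leq W\leq C\dw^2$.

We shall need a splitting of $m$. Let $\chi\in C_c^\infty(-1,1)$ be equal to $1$ near $0$. For $0<s\leq s_0$, put
\[
\ell_s(\rho):=\chi\Big(\frac{\rho-a}s\Big)(\rho^2-a^2)+\chi\Big(\frac{\rho-b}s\Big)(\rho^2-b^2),\qquad M_s(\rho):=\rho^2-\ell_s(\rho).
\]
The function $M_s$ is constant near each well. Thus, for $\rho\in[a-s_0,b]$,
\begin{equation}\label{eq:split}
m=M_s(\rho)+\ell_s(\rho),\qquad |M_s'|\leq C_s\sqrt W,\qquad |\ell_s|\leq C\sqrt W\,\mathbf{1}_{\{\dw\leq s\}} .
\end{equation}
The next lemma is a variant of a standard estimate from the scalar theory~\cite{HT}.

\begin{lemma}\label{lem:wells}
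Let $0<s\leq s_0$, and let $\eta\geq0$ be a test function on $\R^n$ or on $\T^n$. At any time at which $\rho\geq a-s$,
\[
\int_{\{\dw\leq s\}}\eta\Big(\eps|\nabla\rho|^2+\frac W\eps\Big)\leq Cs\int\left(\eta\,e+\eps\eta|\partial_tu|+\eps|\nabla\eta||\nabla u|\right).
\]
\end{lemma}
\begin{proof}
Let $\zeta(\rho)$ equal $\rho-a$ for $\rho\leq a+s$ and $\rho-b$ for $\rho\geq b-s$. Let it vanish at $\bar\rho$ and be affine on the two remaining intervals. Then $|\zeta|\leq s$ and $W'\zeta\geq0$. On $\{\dw<s\}$ we have $\zeta'=1$ and $W'\zeta\geq cW$, while $|\zeta'|\leq Cs$ on $\{\dw>s\}$. Multiply~\eqref{eq:rho} by $\eps\eta\zeta(\rho)$, integrate by parts, and use $\eps\rho|\nabla\omega|^2\leq Ce$.
\end{proof}

\subsection{Two weighted inequalities}
Given $(x_0,t_0)$ and $R\leq1$, for $0<\tau\leq R^2$ we define
\[
\eta_R:=\Big(1-\frac{|x-x_0|^2}{R^2}\Big)_+^2,\qquad \Gamma:=G\eta_R,\qquad \|h\|_t^2:=\int\Gamma\Big(|\nabla h|^2+\frac{h^2}\tau\Big)\d x .
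\]
Note that $c\leq\int\Gamma\d x\leq1$ and $|\nabla\eta_R|^2\leq16R^{-2}\eta_R$.

\begin{lemma}\label{lem:weighted}
Let $h\in C^1(\overline B_R(x_0))$, and let $\nu$ be a measure with $\nu(B_r)\leq Kr^{n-1}$ for all balls of radius $r\leq1$. Then
\[
\min_{\lambda\in\R}\int\Gamma(h-\lambda)^2\d x\leq2\tau\int\Gamma|\nabla h|^2\d x,\qquad \int\Gamma h^2\d\nu\leq CK\sqrt\tau\,\|h\|_t^2 .
\]
\end{lemma}
\begin{proof}
The first estimate is the Brascamp--Lieb variance inequality~\cite{BL}, since the Hessian of $-\log\Gamma$ is at least $1/(2\tau)$. For the second, we use the Meyers--Ziemer inequality~\cite{MZ}
\[
\int|f|\d\nu\leq CK\int|\nabla f|\d x\qquad\mbox{for }f\in C^1\mbox{ supported in a unit ball},
\]
with $f=\Gamma h^2$. We have $2\int\Gamma|h||\nabla h|\leq\sqrt\tau\|h\|_t^2$, so it remains to bound $\int h^2|\nabla\Gamma|$. Let $\Y:=(x-x_0)/\max\{|x-x_0|,\sqrt\tau/2\}$. The weight $\Gamma$ is radially decreasing, and $|\nabla\log\Gamma|\leq C/\sqrt\tau$ where $|x-x_0|\leq\sqrt\tau/2$. Hence
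\[
|\nabla\Gamma|\leq-\Y\cdot\nabla\Gamma+C\tau^{-1/2}\Gamma .
\]
Multiply by $h^2$ and integrate by parts, using $|\Y|\leq1$ and $|\div\Y|\leq C/\sqrt\tau$.
\end{proof}

\section{Energy estimates for slowly varying directors}\label{sec:energy}

Fix $T\geq1$, $r_0\in(0,1/(8\Cin)]$ and $\beta\in(0,1/2]$, and set $\delta:=\eps^\beta$. Let $t_1\in(0,T]$. All cylinders below have their vertex in $\R^n\times[0,t_1]$. In this section and in Section~\ref{sec:nash}, we assume that on $\T^n\times[0,t_1]$
\begin{gather}
u\neq0\qquad\mbox{and}\qquad\osc_{Q_{r_0}}\omega\leq\tfrac12\quad\mbox{for every cylinder }Q_{r_0},\label{hp:O}\\
\rho\geq a/2\qquad\mbox{and}\qquad\eps|\nabla\omega|\leq\delta .\label{hp:G}
\end{gather}
It is essential that \emph{the constants $C$, $c$ do not depend on $r_0$, $\beta$ or $t_1$}. We write $C_0$ for constants that may also depend on $r_0$. All statements hold for $\eps$ below a threshold, which may depend on $r_0$ and $\beta$ but not on $t_1$.

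\subsection{The discrepancy and the monotonicity formula}
We start with a perturbed Modica estimate, proved by the method of~\cite{HT,TT}.

\begin{lemma}\label{lem:modica}
On $\T^n\times[0,t_1]$ we have $\rho\geq a-C\delta^2$ and $\frac{\eps^2}2|\nabla\rho|^2\leq W+C\sqrt\delta$.
\end{lemma}
\begin{proof}
Rescale so that $\eps=1$. Then $\partial_t\rho-\Delta\rho+W'(\rho)=f$, where $|f|\leq b\delta^2$ and $|\nabla f|\leq C\delta$ by~\eqref{eq:reg} and~\eqref{hp:G}. The constant $a-4b\delta^2/W''(a)$ is a strict subsolution, which proves the first claim.

For $\lambda\in(0,1]$, let
\[
g(\rho):=\lambda\big(1+b^2-\tfrac12(\rho-\bar\rho)^2\big)\geq\lambda,\qquad P:=\tfrac12|\nabla\rho|^2-W-g .
\]
Initially $P<0$, and
\[
(\partial_t-\Delta)P=-|\nabla^2\rho|^2+(W'+g')W'-\lambda|\nabla\rho|^2+\nabla f\cdot\nabla\rho-(W'+g')f .
\]
Suppose that $P$ reaches $0$ for a first time. At that point $|\nabla\rho|^2\geq2\lambda$ and $\nabla^2\rho\,\nabla\rho=(W'+g')\nabla\rho$, so that $|\nabla^2\rho|^2\geq(W'+g')^2$. Therefore
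\[
0\leq-W'g'-2\lambda^2+C\delta .
\]
Now $-W'g'=\lambda W'(\rho)(\rho-\bar\rho)$ is non-positive on $[a,b]$, and it is at most $C\delta^2$ on $[a-C\delta^2,a]$. This is a contradiction if $\lambda$ is a large enough multiple of $\sqrt\delta$.
\end{proof}

\begin{prop}\label{prop:energy}
For all $t\leq t_1$, all $r\leq1$, and all balls and cylinders of radius $r$,
\begin{equation}\label{eq:local}
\mu_{\eps,t}(B_r)\leq Cr^{n-1},\qquad \int_{Q_r}|\nabla\omega|^2\leq C_0r^n,\qquad \int_{Q_r}\xi^+\leq C_0\delta^{1/6}r^{n+1}.
\end{equation}
Moreover, for every $(x_0,t_0)$ with $0<t_0\leq t_1$,
\begin{equation}\label{eq:gauss}
\sup_{t<t_0}\int\sqrt\tau\,G\,e+\int_0^{t_0}\!\!\int\eps\sqrt\tau\,G|\D u|^2\leq C,\qquad \int_0^{t_0}\!\!\int G|\nabla\omega|^2\leq C_0|\log\eps| .
\end{equation}
\end{prop}

\begin{proof}
Let $\Lambda:=1+\sup r^{1-n}\mu_{\eps,t}(B_r(x))$, the supremum being over $x\in\R^n$, $t\leq t_1$ and $r\leq1$. It is finite by~\eqref{eq:reg}. Below, $\eta(x)$ is a cut-off function equal to $1$ on $B_r$ and supported in $B_{2r}$, with $|\nabla\eta|\leq2/r$.

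\setcounter{step}{0}
\begin{step}[The transversal energy]
From~\eqref{eq:energy} with $\phi=\eta^2$, Young's inequality and the Cauchy--Schwarz inequality, for $r\leq2$ we obtain
\begin{equation}\label{eq:diss}
\int_{Q_r}\eps|\partial_tu|^2\leq C\Lambda r^{n-1},\qquad \int_{Q_r}\sqrt W\,|\partial_tu|\leq C\Lambda r^n .
\end{equation}
Let $r\leq r_0/2$ and $\psi:=1-\omega\cdot\omega(x_0,t_0)$. On $Q_{2r}(x_0,t_0)$ we have $0\leq\psi\leq1/8$ by~\eqref{hp:O}, so $\cL\psi\leq-\frac78m|\nabla\omega|^2$ by~\eqref{eq:omega}. Multiply by $\eta^2$ and integrate over the time interval of $Q_r$. Since $|\nabla\psi|\leq|\nabla\omega|$, Young's inequality gives
\[
\int_{Q_r}|\nabla\omega|^2\leq Cr^n+C\Big|\iint\eta^2m\,\partial_t\psi\Big| .
\]
Split $m$ as in~\eqref{eq:split}, with $s=s_0$, and integrate by parts in time in the term containing $M_s$. The last integral is then at most $Cr^n+C\int_{Q_{2r}}\sqrt W|\partial_tu|\leq C\Lambda r^n$. Radii larger than $r_0/2$ are handled by covering. Together with~\eqref{hp:G}, this shows that for all $r\leq1$
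\begin{equation}\label{eq:cacc}
\int_{Q_r}|\nabla\omega|^2\leq C_0\Lambda r^n\min\{1,\delta^2r^2/\eps^2\}\leq C_0\Lambda\,\delta\,r^{n+1}/\eps .
\end{equation}
\end{step}

\begin{step}[The discrepancy]
Let $s:=\delta^{1/6}$. By Lemma~\ref{lem:modica},
\[
\xi^+\leq C\eps|\nabla\omega|^2+\mathbf{1}_{\{\dw\leq s\}}\,\eps|\nabla\rho|^2+C\frac{\sqrt\delta}{s^2}\,\frac W\eps .
\]
If $\eps\leq r\leq1$, then Lemma~\ref{lem:wells}, \eqref{eq:diss} and the Cauchy--Schwarz inequality bound the integral of the middle term over $Q_r$ by $Cs\Lambda r^{n+1}$. If $r\leq\eps$, we use the pointwise bound $\xi^+\leq C\sqrt\delta/\eps$ instead. With~\eqref{eq:cacc}, we obtain
\begin{equation}\label{eq:xi}
\int_{Q_r}\xi^+\leq C_0\Lambda\,\delta^{1/6}r^{n+1}\min\{1,r/\eps\}\qquad(r\leq1).
\end{equation}
\end{step}

\begin{step}[Conclusion]
Let $t_0\leq t_1+1$. Suppose that $f\geq0$ has integral at most $K$ on every cylinder of radius $r$. By the Gaussian decay of $G$, the integral of $Gf$ over $\{r^2/4\leq\tau\leq r^2,\ 0\leq t\leq t_1\}$ is at most $CKr^{-n}$. For $r=1$, the same holds on $\{\tau\geq1/4,\ 0\leq t\leq t_1\}$. Summing~\eqref{eq:xi} over dyadic radii, we find
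\[
\int_0^{\min\{t_0,t_1\}}\!\!\int\tau^{-1/2}G\,\xi^+\leq C_0\Lambda\,\delta^{1/6}|\log\eps| .
\]
At $t=0$ we have $\int\sqrt\tau Ge\leq C$, by~\eqref{hp:data}. Integrating~\eqref{eq:huisken} over $(0,t)$ with $t_0=t+r^2$ therefore gives
\[
\Lambda\leq C+C_0\Lambda\,\delta^{1/6}|\log\eps| .
\]
For small $\eps$ we have $C_0\delta^{1/6}|\log\eps|\leq1/2$, so $\Lambda\leq C$. This proves~\eqref{eq:local}. The first part of~\eqref{eq:gauss} now follows from~\eqref{eq:huisken}, and the second from dyadic summation of~\eqref{eq:cacc}.\qedhere
\end{step}
\end{proof}

\subsection{The auxiliary modulus $\hat\rho$}
We would like to treat $\D m$ as an $L^2$ function on the interface. However, \eqref{eq:gauss} gives this only for $\sqrt W\,\D\rho$. We therefore replace $\rho$ by a nearby function, whose dilation derivative near the wells is controlled by that of $\rho$ in the transition layer.

Choose a smooth non-decreasing $N:\R\to\R$, with $N'$ compactly supported in $(a,b)$, such that $A:=W'+N$ has positive derivative on $[a-s_0,b]$. Extend $A$ smoothly from this interval to $\R$, so that $0<\kappa\leq A'\leq C$. Let $\hat\rho^0$ and $\hat\rho$ be the periodic solutions of
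\[
-\eps^2\Delta\hat\rho^0+A(\hat\rho^0)=N(\rho^0),\qquad
\eps^2(\partial_t-\Delta)\hat\rho+A(\hat\rho)=N(\rho),\quad\hat\rho(\cdot,0)=\hat\rho^0 .
\]
Then $\partial_t\hat\rho(\cdot,0)=0$. Since $A(a)\leq N\leq A(b)$, the maximum principle, applied to these equations and to their derivatives, gives
\begin{equation}\label{eq:hat-reg}
a\leq\hat\rho\leq b,\qquad\eps|\nabla\hat\rho|+\eps^2|\partial_t\hat\rho|\leq C .
\end{equation}

\begin{lemma}\label{lem:hat}
Let $0<t_0\leq t_1$, $x_0\in\R^n$ and $z:=\hat\rho-\rho$. Then
\begin{equation}\label{eq:z}
\int_0^{t_0}\!\!\int G\Big(|\nabla z|^2+\frac{z^2}{\eps^2}\Big)\leq C .
\end{equation}
Moreover, there is a function $\vartheta(t)$ with $\int_0^{t_0}\vartheta^2\leq C$ such that
\begin{equation}\label{eq:defect}
\int\Gamma\,|h|\,|\D\hat\rho|\d x\leq\vartheta(t)\,\|h\|_t
\end{equation}
whenever $0<t<t_0$, $\tau\leq R^2\leq1$ and $h\in C^1(\overline B_R(x_0))$.
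\end{lemma}

\begin{proof}
\setcounter{step}{0}
\begin{step}[Proof of~\eqref{eq:z}]
We have $(\partial_t-\Delta)z+\eps^{-2}(A(\hat\rho)-A(\rho))=\rho|\nabla\omega|^2$. Multiplying by $z$ and using Young's inequality and~\eqref{hp:G}, we get
\[
(\partial_t-\Delta)\frac{z^2}2+|\nabla z|^2+\frac{\kappa z^2}{2\eps^2}\leq C\eps^2|\nabla\omega|^4\leq C\delta^2|\nabla\omega|^2 .
\]
Integrate against $G$. Since $|z|\leq b$, \eqref{eq:gauss} bounds the left-hand side of~\eqref{eq:z} by $C+C_0\delta^2|\log\eps|\leq C$.
\end{step}

\begin{step}[A pointwise bound for $\D\hat\rho$]
Let $U:=2\tau\D\hat\rho$. The identity $(\partial_t-\Delta)(2\tau\D)=(2\tau\D-2)(\partial_t-\Delta)$ gives
\[
\eps^2(\partial_t-\Delta)U+A'(\hat\rho)U=2\tau N'(\rho)\,\D\rho+2\big(A(\hat\rho)-N(\rho)\big).
\]
Here $|N'(\rho)|\leq C\sqrt W$ and $|A(\hat\rho)-N(\rho)|\leq C(\sqrt W+|z|)$. Also, $|U(x,0)|\leq C|x-x_0|/\eps$, because $\partial_t\hat\rho(\cdot,0)=0$. Let $P_t$ be the heat semigroup on $\R^n$, and set
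\[
\cK f(t):=\int_0^t\eps^{-2}\exp\big(-\kappa(t-t')/\eps^2\big)\,P_{t-t'}f(t')\d t' .
\]
Since $U$ grows at most linearly, Kato's inequality and the comparison principle yield $|U|\leq C(U_1+U_2)$, where
\[
U_1:=\cK\big(\sqrt W\,\tau|\D\rho|\big),\qquad U_2:=\cK\big(\sqrt W+|z|\big)+\exp(-\kappa t/\eps^2)\,P_t|U(\cdot,0)| .
\]
For $t'\leq t\leq t_0-\eps^2$ we have $P_{t-t'}G(t)=G(t')$ and $\tau(t')/\tau(t)\leq1+(t-t')/\eps^2$. Hence, by Fubini's theorem, for $f\geq0$ and $p\in\{1,3/2\}$,
\begin{equation}\label{eq:fubini}
\int_0^{t_0-\eps^2}\!\!\int\tau^{-p}G\,\cK f\leq C\int_0^{t_0-\eps^2}\!\!\int\tau^{-p}Gf .
\end{equation}
\end{step}

\begin{step}[Proof of~\eqref{eq:defect}]
Suppose first that $\tau\geq\eps^2$. The measure $\nu:=\eps^{-1}(\cK W)(t)\d x$ is dominated by a superposition, with total weight at most $1/\kappa$, of translates of the measures $\mu_{\eps,t'}$. Thus $\nu(B_r)\leq Cr^{n-1}$ for $r\leq1$. Since $U_1^2\leq(\cK W)\,\cK(\tau^2|\D\rho|^2)$, Lemma~\ref{lem:weighted} gives
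\[
\int\Gamma|h|\frac{U_1}\tau\leq\Big(\int\Gamma h^2\d\nu\Big)^{1/2}\Big(\frac\eps{\tau^2}\int G\,\cK(\tau^2|\D\rho|^2)\Big)^{1/2}\leq C\vartheta_1\|h\|_t ,
\]
where $\vartheta_1^2:=\eps\tau^{-3/2}\int G\,\cK(\tau^2|\D\rho|^2)$. By~\eqref{eq:fubini} and~\eqref{eq:gauss},
\[
\int_0^{t_0-\eps^2}\vartheta_1^2\leq C\int_0^{t_0}\!\!\int\eps\sqrt\tau\,G|\D\rho|^2\leq C .
\]
Next, $\int\Gamma|h|U_2/\tau\leq\vartheta_2\|h\|_t$, where $\vartheta_2^2:=\tau^{-1}\int GU_2^2$. By Jensen's inequality and~\eqref{eq:fubini},
\[
\int_0^{t_0-\eps^2}\vartheta_2^2\leq C\int_0^{t_0-\eps^2}\Big(\frac1\tau\int G\,(W+z^2)+\frac{t_0}{\eps^2\tau}\exp(-\kappa t/\eps^2)\Big)\d t .
\]
The right-hand side is at most $C$. Indeed, $\int GW\leq C\eps/\sqrt\tau$ by~\eqref{eq:gauss}, the term with $z^2$ is bounded by~\eqref{eq:z}, and $t_0/\tau\leq1+t/\eps^2$. So we may take $\vartheta=C(\vartheta_1+\vartheta_2)$ when $\tau\geq\eps^2$.

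When $\tau<\eps^2$, \eqref{eq:defect} holds with $\vartheta^2:=\tau\int G|\D\hat\rho|^2$. By~\eqref{eq:hat-reg} this is at most $C\eps^{-2}$, so its integral over this range is bounded too.\qedhere
\end{step}
\end{proof}

\section{H\"older estimates for the director}\label{sec:harnack}

\subsection{A weak Harnack inequality}\label{sec:nash}
We still assume~\eqref{hp:O} and~\eqref{hp:G}. We write $Q_R^-(x_0,t_0):=B_{R/2}(x_0)\times(t_0-R^2,\,t_0-R^2/4)$.

\begin{prop}\label{prop:harnack}
Let $R\leq1$, and let $\psi\geq0$ be smooth, with $\cL\psi\geq0$ in $Q_R(x_0,t_0)$. Assume that either
\begin{enumerate}
\item[(a)] $t_0\geq R^2$ and $|\{\psi\geq1\}\cap Q_R^-|\geq\frac14|Q^-_R|$, or
\item[(b)] $t_0\leq R^2$ and $\psi(\cdot,0)\geq1$ on $B_R(x_0)$.
\end{enumerate}
Then $\psi(x_0,t_0)\geq c$.
\end{prop}

\begin{proof}
Adding an arbitrarily small constant, we may assume $\psi>0$. We may also assume $t_0>0$. Set
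\[
g:=\log\psi,\qquad\hat m:=\hat\rho^2,\qquad p:=\hat m\Gamma,\qquad I(t):=\int p,\qquad\bar g(t):=\frac1{I(t)}\int pg,\qquad h:=g-\bar g .
\]
We have $c\leq I\leq C$, and $\bar g(t)\to g(x_0,t_0)$ as $t\to t_0$. Since $\bar g$ minimises $\lambda\mapsto\int p(g-\lambda)^2$, Lemma~\ref{lem:weighted} gives
\begin{equation}\label{eq:poinc}
\|h\|_t^2\leq C\int p|\nabla g|^2 .
\end{equation}

\setcounter{step}{0}
\begin{step}[The differential inequality]
We have $\partial_tg\geq\Delta g+\nabla\log m\cdot\nabla g+|\nabla g|^2$. Integration by parts then gives
\[
\int p\,\partial_tg\geq\int p|\nabla g|^2+\int p\,\nabla g\cdot\Big(\nabla\log\frac m{\hat m}-\X-\nabla\log\eta_R\Big).
\]
Since $\partial_tG=-\div(G\X)$, we also have
\[
\partial_tp=\Gamma\,\D\hat m-\div(p\X)+p\,\X\cdot\nabla\log\eta_R .
\]
Now $I\bar g'=\int p\,\partial_tg+\int h\,\partial_tp$. The two terms $\pm\int p\,\X\cdot\nabla g$ cancel, and
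\[
I\bar g'\geq\int p|\nabla g|^2+\int p\,\nabla g\cdot\Big(\nabla\log\frac m{\hat m}-\nabla\log\eta_R\Big)+\int\Gamma h\,\D\hat m+\int ph\,\X\cdot\nabla\log\eta_R .
\]
The term with $\D\hat m=2\hat\rho\,\D\hat\rho$ is estimated by~\eqref{eq:defect}. For the others we use
\[
\Big|\nabla\log\frac m{\hat m}\Big|\leq C\Big(|\nabla z|+\frac{|z|}\eps\Big),\qquad\int p\,(1+\tau|\X|^2)\,|\nabla\log\eta_R|^2\leq\frac C{R^2}.
\]
By~\eqref{eq:poinc} and Young's inequality, we arrive at
\begin{equation}\label{eq:nash}
\bar g'\geq c\,\|h\|_t^2-\Theta,\qquad\Theta:=C\Big(\vartheta^2+R^{-2}+\int G\big(|\nabla z|^2+\eps^{-2}z^2\big)\Big).
\end{equation}
By Lemma~\ref{lem:hat}, the integral of $\Theta$ over the time interval of $Q_R$ is at most a constant $C_1$.
\end{step}

\begin{step}[Conclusion]
In case (b) we have $\bar g(0)\geq0$, so $g(x_0,t_0)\geq-C_1$.

In case (a), let $L:=-g(x_0,t_0)$. We may assume $L\geq2C_1$. By~\eqref{eq:nash}, the function $y(t):=-\bar g(t)+\int_t^{t_0}\Theta$ is non-increasing, and it tends to $L$ as $t\to t_0$. Hence $y\geq L$ and $-\bar g\geq y/2$.

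By assumption, there is a set of times $J\subset(t_0-R^2,t_0-R^2/4)$, with $|J|\geq cR^2$, at which $g\geq0$ on at least one eighth of $B_{R/2}(x_0)$. On that part of the ball, $h\geq y/2$ and $\Gamma\geq cR^{-n}$. Therefore $y'\leq-cR^{-2}y^2$ on $J$. Integrating $(1/y)'$, we obtain $1/L\geq c$.\qedhere
\end{step}
\end{proof}

\begin{corollary}\label{cor:holder}
Let $R\leq1$. Let $v,w$ be smooth solutions of $\cL v=Vv$ and $\cL w=Vw$ in $Q_R(x_0,t_0)$, where $V\geq0$ and $0<c_0\leq w\leq1$. Set $\varphi:=v/w$. If $Q_R$ meets $\{t=0\}$, assume that $\varphi(\cdot,0)$ is $L$-Lipschitz. Then
\[
\osc_{Q_r(x_0,t_0)}\varphi\leq C\Big(\frac rR\Big)^\alpha\Big(\osc_{Q_R(x_0,t_0)}\varphi+LR\Big)\qquad(r\leq R).
\]
Here $C$ and $\alpha\in(0,1)$ depend also on $c_0$, but not on $r_0$ or $\beta$.
\end{corollary}
\begin{proof}
By the usual iteration, it suffices to prove that, for a small $\iota=\iota(n)>0$,
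\begin{equation}\label{eq:decay}
\osc_{Q_{\iota r}}\varphi\leq(1-c)\osc_{Q_r}\varphi+2Lr\qquad(r\leq R).
\end{equation}
Let $\varphi_-$ and $\varphi_+$ be the minimum and the maximum of $\varphi$ on $Q_r$. Both $w(\varphi-\varphi_-)$ and $w(\varphi_+-\varphi)$ are non-negative supersolutions of $\cL$ there.

Suppose $t_0\geq r^2/4$. One of these two functions is at least $\frac{c_0}2(\varphi_+-\varphi_-)$ on half of $Q^-_{r/4}(x_0,t_0)$. If $\iota$ is small, the same bound holds on a quarter of $Q^-_{r/4}(x,t)$ for every $(x,t)\in Q_{\iota r}$. Case (a) of Proposition~\ref{prop:harnack} then gives~\eqref{eq:decay}.

Suppose $t_0<r^2/4$. Let $\lambda_-\leq\lambda_+$ be the extreme values of $\varphi(\cdot,0)$ on $\overline B_r(x_0)$. Case (b), with radius $r/2$, gives $\varphi-\varphi_-\geq c(\lambda_--\varphi_-)$ and $\varphi_+-\varphi\geq c(\varphi_+-\lambda_+)$ on $Q_{\iota r}$. Since $\lambda_+-\lambda_-\leq2Lr$, \eqref{eq:decay} follows again.
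\end{proof}

\subsection{Removing the provisional assumptions}
From now on, $\alpha$ is the exponent of Corollary~\ref{cor:holder} for $c_0=7/8$. It does not depend on $\beta$, so we may \emph{choose} $\beta:=\alpha/3$.

\begin{lemma}\label{lem:boot}
For $\eps$ small, \eqref{hp:O} implies~\eqref{hp:G} and
\begin{equation}\label{eq:holder}
\osc_{Q_r}\omega\leq C(r/r_0)^\alpha\qquad(r\leq r_0).
\end{equation}
\end{lemma}
\begin{proof}
The inequalities~\eqref{hp:G} are strict at $t=0$. Suppose they hold up to a time $t'\leq t_1$. Take a vertex $(x_0,t_0)$ with $t_0\leq t'$, and let $\e:=\omega(x_0,t_0)$. On $Q_{r_0}$ we have $\omega\cdot\e\geq7/8$. By~\eqref{eq:omega}, Corollary~\ref{cor:holder} applies to each component of $\omega/(\omega\cdot\e)$, with $V=m|\nabla\omega|^2$. Since $\omega$ is a $1$-Lipschitz function of this vector, \eqref{eq:holder} holds up to time $t'$.

Interpolating between~\eqref{eq:holder} with $r=\eps$ and the bound $\eps^2|\nabla^2\omega|\leq C$, we get
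\[
\eps|\nabla\omega|\leq C(\eps/r_0)^{\alpha/2}\leq\delta/2 .
\]
Also, $\rho\geq3a/4$ by Lemma~\ref{lem:modica}. So~\eqref{hp:G} is strict up to time $t'$, and by continuity it holds up to $t_1$.
\end{proof}

Let $t_\eps(r_0)\in(0,\infty]$ be the supremum of the times $t_1$ for which~\eqref{hp:O} holds. It is positive because $2\Cin r_0\leq1/4$.

\begin{prop}\label{prop:time}
Let $T\geq1$.
\begin{enumerate}
\item[(a)] Let $\eps$ be small, depending on $T$ and $r_0$. If~\eqref{hp:O} holds up to a time $t'\geq0$ with $1/4$ in place of $1/2$, then $t_\eps(r_0)\geq\min\{T,\,t'+cr_0^2\}$.
\item[(b)] Assume that $k=2$, or that $\omega^0_\eps\cdot\e\geq c_0>0$. Then there is $r_0>0$ such that $t_\eps(r_0)\geq T$ for all small $\eps$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $t_1:=t_\eps(r_0)<T$. By Lemma~\ref{lem:boot}, $\rho\geq a/2$ up to time $t_1$. Hence~\eqref{hp:O} and~\eqref{hp:G} hold on $[0,t_1]$ and, by maximality,
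\begin{equation}\label{eq:sat}
\osc_{Q_{r_0}}\omega=\tfrac12\quad\mbox{for some cylinder with vertex in }\R^n\times[0,t_1].
\end{equation}

(a) If $t_1\leq t'+cr_0^2$ with $c$ small, then~\eqref{eq:holder} gives $|\omega(x,t)-\omega(x,t')|\leq1/16$ for $t'\leq t\leq t_1$. All the oscillations in~\eqref{eq:sat} are then at most $3/8$, a contradiction.

(b) It suffices to show that $\osc_{Q_r}\omega\leq Cr^{\alpha'}$ for $r\leq1$, with $C$ and $\alpha'>0$ independent of $r_0$. Indeed, this contradicts~\eqref{eq:sat} if $r_0$ was chosen small enough.

Let $k=2$. Write $\omega=(\cos\varphi,\sin\varphi)$ with $\varphi$ smooth on $\R^n\times[0,t_1]$. Then $\cL\varphi=0$ and $\varphi(\cdot,0)$ is $\Cin$-Lipschitz. The function $\varphi-\varphi(\cdot,0)$ is periodic; let $S(t)$ be the maximum of its modulus up to time $t$. Corollary~\ref{cor:holder}, with $w=1$ and $R=1$, gives
\[
\osc_{Q_r(x_0,t_0)}\varphi\leq Cr^\alpha\big(S(t_0)+1\big).
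\]
Fix $r$ so that $Cr^\alpha\leq1/2$. For $t\leq t''\leq\min\{t+r^2,t_1\}$ we then have $S(t'')\leq S(t)+\frac12(S(t'')+1)$, that is, $S(t'')\leq2S(t)+1$. Thus $S(t_1)\leq C$, and the claim follows.

If instead $\omega^0\cdot\e\geq c_0$, then $\omega\cdot\e\geq c_0$ up to time $t_1$, by~\eqref{eq:omega} and the maximum principle. Corollary~\ref{cor:holder} with $R=1$, applied to the components of $\omega/(\omega\cdot\e)$, proves the claim.
\end{proof}

\section{Proofs of Theorem~\ref{thm:circles} and Theorem~\ref{thm:spheres}}\label{sec:proof}

We first show that, at a fixed time, a power rate for the transversal energy and for $\xi^+$ implies integrality.

\begin{prop}\label{prop:slice}
Fix a time $t$ and a sequence $\eps=\eps_j\to0$ such that $\mu_{\eps,t}\rightharpoonup^*\mu$, with $\mu(B_r)\leq Cr^{n-1}$ for $r\leq1$. Assume that at time $t$, for some $\gamma>0$,
\begin{equation}\label{hp:slice}
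\min\rho\geq a-o(1),\qquad\int_{\T^n}\big(\xi^++\eps|\nabla\omega|^2\big)\leq\eps^\gamma,\qquad\sup_j\int_{\T^n}\eps|\partial_tu|^2<\infty .
\end{equation}
Then $\sigma^{-1}\mu$ is the weight of an integral varifold with mean curvature $H\in L^2(\mu)$. Moreover, for every $C^1$ function $\phi\geq0$,
\begin{equation}\label{eq:H}
\eps\,\partial_tu\cdot\nabla u\d x\rightharpoonup^*-H\mu,\qquad\int\phi|H|^2\d\mu\leq\liminf_j\int\eps\phi|\partial_tu|^2 .
\end{equation}
\end{prop}

\begin{proof}
In this proof, $C$ may depend on the supremum in~\eqref{hp:slice}. Write $\mu_j:=\mu_{\eps_j,t}$ and $\lambda_j:=\eps|\partial_tu||\nabla u|\d x$. The masses of $\lambda_j$ are bounded. Since a rectifiable varifold is determined by its weight, we may pass to subsequences freely. We thus assume that $\lambda_j\rightharpoonup^*\lambda$ and $\xi^-\d x\rightharpoonup^*\xi_\star\leq\mu$. By differentiation of measures,
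\begin{equation}\label{eq:lambda}
\lambda(\overline B_r(x))=O(r^{n-1})\quad\mbox{as }r\to0,\qquad\mbox{for $\mu$-a.e.\ }x .
\end{equation}

\setcounter{step}{0}
\begin{step}[Lower density bound]
Fix $L$ large. Call $x$ \emph{good} for the index $j$ if $\dw(x)>1/L$ and, for all $r\leq1/4$,
\[
\lambda_j(B_r(x))\leq L\mu_j(B_r(x)),\qquad\int_{B_r(x)}\xi^+\leq\eps^{\gamma/2}\mu_j(B_r(x)).
\]
By the Besicovitch covering theorem, Lemma~\ref{lem:wells} and~\eqref{hp:slice}, the remaining points have $\mu_j$-measure at most $C/L+o(1)$.

At a good point, let $f(r):=r^{1-n}\mu_j(B_r(x))$. Then $f(\eps)\geq c_L>0$ by~\eqref{eq:reg}, and $f'\geq-(L+\eps^{\gamma/2}/r)f$ by~\eqref{eq:static}. Since $\eps^{\gamma/2}|\log\eps|\to0$, it follows that $f\geq c_L'>0$ on $[\eps,1/4]$.

Let $\Sigma_L$ be the closed set of subsequential limits of good points as $j\to\infty$. The lower density of $\mu$ is positive on $\Sigma_L$. A compact set disjoint from $\Sigma_L$ contains no good point for large $j$, so $\mu(\T^n\setminus\Sigma_L)\leq C/L$. As $L$ is arbitrary, $\mu$ has positive lower density $\mu$-almost everywhere.
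\end{step}

\begin{step}[Equipartition and rectifiability]
Integrate~\eqref{eq:static} over $(r',1/4)$, then let $j\to\infty$ and $r'\to0$. By~\eqref{hp:slice} and~\eqref{eq:lambda}, for $\mu$-a.e.\ $x$,
\[
\int_0^{1/4}r^{-n}\xi_\star(B_r(x))\d r\leq C+\int_0^{1/4}r^{1-n}\lambda(\overline B_r(x))\d r<\infty .
\]
By Step~1, $\liminf_{r\to0}\xi_\star(B_r(x))/\mu(B_r(x))=0$ for $\mu$-a.e.\ $x$. Hence $\xi_\star=0$, and $\int|\xi|\to0$.

Let $\nu:=\nabla\rho/|\nabla\rho|$, or any unit vector where $\nabla\rho=0$. Let $\V_j$ be the varifold with weight $\mu_j$ and planes $\nu^\perp$, and assume $\V_j\rightharpoonup^*\V$. Then
\[
|\bS-e\,(\mathrm{Id}-\nu\otimes\nu)|\leq C\big(|\xi|+\eps|\nabla\omega|^2\big)\to0\quad\mbox{in }L^1 .
\]
Therefore, for every $C^1$ vector field $\Y$,
\[
\delta\V(\Y)=\lim_j\int\bS:\nabla\Y=\lim_j\int\eps\,\partial_tu\cdot(\Y\cdot\nabla)u .
\]
Also, $\eps|\nabla u|^2\d x=(e+\xi)\d x\rightharpoonup^*\mu$. The Cauchy--Schwarz inequality, applied with $\phi\Y$ in place of $\Y$, shows that $\V$ has mean curvature $H\in L^2(\mu)$ and that~\eqref{eq:H} holds. By Step~1 and Allard's theorem, $\V$ is rectifiable.
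\end{step}

\begin{step}[Blow-up]
Let $x$ be a point where~\eqref{eq:lambda} holds and $\V$ has a tangent plane, with multiplicity $\theta$. Almost every point is of this type. We may assume that the plane is $\{y_n=0\}$, and we write $y=(y',y_n)$. Fix $s\in(0,s_0)$.

Take $r_i\to0$ and consider the maps $y\mapsto u_{\eps_j}(x+r_iy,t)$, with parameter $\eps_j/r_i$, where $j=j(i)$ is large. We keep the notation $u$, $\rho$, $\eps$, $e$, $\xi$, $\bS$ for the rescaled objects. If $j(i)$ grows fast enough, then $\eps\to0$, the rescaled varifolds converge to the plane with multiplicity $\theta$, and
\begin{equation}\label{eq:blow}
\int_{B_2}\big(|\xi|+\eps|\nabla\omega|^2+\eps|\nabla_{y'}u|^2+|\div\bS|\big)\to0,\qquad\int_{B_2\cap\{\dw\leq s\}}e\leq Cs .
\end{equation}
Here the third term tends to zero by varifold convergence and the smallness of the second. The integral of the fourth is at most $r_i^{2-n}\lambda_j(B_{2r_i}(x))=O(r_i)$. The last bound follows from Lemma~\ref{lem:wells}, with $C$ independent of $s$.

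Let $\chi\in C_c^\infty(-1,1)$ be equal to $1$ on $[-\frac12,\frac12]$. For $|y'|<1$, set $\theta_i(y'):=\int\chi(y_n)\,e\d y_n$. For $l<n$,
\[
\partial_l\theta_i=\sum_{l'<n}\partial_{l'}\int\chi\,\eps\,\partial_lu\cdot\partial_{l'}u\d y_n+\int\big(\chi\,(\div\bS)_l+\chi'\,\bS_{ln}\big)\d y_n .
\]
The energy in $B_2\cap\{|y_n|\geq1/2\}$ tends to zero. By~\eqref{eq:blow} and Lemma~\ref{lem:constancy}, $\theta_i\to\theta$ locally in measure.

By Chebyshev's inequality, we can now choose $y_i'$ with the following properties. On $(-1,1)$, let
\[
q_i:=\rho(y_i',\cdot),\qquad e_i:=\frac\eps2(q_i')^2+\frac{W(q_i)}\eps,\qquad\xi_i:=\frac\eps2(q_i')^2-\frac{W(q_i)}\eps .
\]
Then
\begin{equation}\label{eq:line}
\int_{-1}^1e_i\to\theta,\qquad\int_{-1}^1|\xi_i|+\int_{\{1/2\leq|y_n|<1\}}e_i\to0,\qquad\int_{\{\dw\leq s\}}e_i\leq Cs .
\end{equation}
\end{step}

\begin{step}[Counting transitions]
By~\eqref{eq:reg}, $\eps\xi_i$ is $C/\eps$-Lipschitz. So $\int|\xi_i|\to0$ forces $\eps\xi_i\to0$ uniformly. Hence, for large $i$, $q_i'\neq0$ on the set $\{\dw>s\}=\{a+s<q_i<b-s\}$. This set does not meet $\{|y_n|\geq1/2\}$, by~\eqref{eq:line} and the bound $|q_i'|\leq C/\eps$. Thus each of its components is an interval which $q_i$ maps monotonically onto $(a+s,b-s)$. Let $l_i$ be the number of components. Since $0\leq e_i-\sqrt{2W(q_i)}\,|q_i'|\leq|\xi_i|$, we obtain
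\[
\Big|\theta-l_i\int_{a+s}^{b-s}\sqrt{2W}\Big|\leq Cs+o(1).
\]
Letting $i\to\infty$ and then $s\to0$, we conclude that $\theta\in\sigma\mathbb{N}$.\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circles} and Theorem~\ref{thm:spheres}]
\setcounter{step}{0}
\begin{step}[The time $T_\star$ and compactness]
Pass to a subsequence with $\eps_j\leq2^{-j}$ such that $t_{\eps_j}(1/l)$ has a limit in $[0,\infty]$ for every integer $l\geq8\Cin$. Let $T_\star$ be the supremum of these limits. Proposition~\ref{prop:time}(a), with $t'=0$, gives $T_\star>0$. Proposition~\ref{prop:time}(b) gives $T_\star=\infty$ if $k=2$ or if $\omega_\eps^0\cdot\e\geq c_0$.

Let $T<T_\star$. For some $r_0$, \eqref{hp:O} holds on $[0,T]$ for all large $j$. From now on, constants may depend on this $r_0$. Statement~(i) follows from Lemma~\ref{lem:boot}, Lemma~\ref{lem:modica} and Proposition~\ref{prop:energy}. By a diagonal argument, we can arrange the following for all $T<T_\star$.

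First, $\omega_\eps\to\omega_\star$ uniformly and $\nabla\omega_\eps\rightharpoonup\nabla\omega_\star$ in $L^2$, by~(i).

Second, $\mu_{\eps,t}\rightharpoonup^*\mu_t$ for every $t$. This follows from Helly's theorem, because $t\mapsto\int\phi\d\mu_{\eps,t}$ has uniformly bounded variation for each $\phi\in C^1(\T^n)$, by~\eqref{eq:energy}.

Third, $\Phi_\eps:=\int_a^{\rho_\eps}\sqrt{2W}$ is bounded in $BV(\T^n\times(0,T))$, with $|\nabla\Phi_\eps|\leq e_\eps$, and $\iint W\to0$. So $\rho_\eps\to\rho_\star$ almost everywhere and in $L^1$, and the statements on $E$ follow by lower semicontinuity.
\end{step}

\begin{step}[Brakke's inequality]
By~\eqref{eq:local}, $\int_0^T\int_{\T^n}(\xi^++\eps|\nabla\omega|^2)\leq C\eps^{\beta/6}$. By the Borel--Cantelli lemma, for a.e.\ $t$ the second condition in~\eqref{hp:slice} holds for all large $j$, with $\gamma=\beta/12$. For a $C^2$ function $\phi>0$, set
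\[
J_j(t):=\int_{\T^n}\left(\eps\phi|\partial_tu|^2+\eps\,\partial_tu\cdot(\nabla\phi\cdot\nabla)u\right)\geq\frac12\int_{\T^n}\eps\phi|\partial_tu|^2-C_\phi .
\]
By Fatou's lemma, $\liminf_jJ_j(t)$ is finite for a.e.\ $t$. For such $t$, Proposition~\ref{prop:slice} applies along a subsequence realising the lower limit. Thus $\sigma^{-1}\mu_t$ is integral, and
\[
\liminf_jJ_j(t)\geq\int\big(\phi|H|^2-\nabla\phi\cdot H\big)\d\mu_t .
\]
Integrating~\eqref{eq:energy} in time and using Fatou's lemma again, we obtain~\eqref{eq:brakke} for $\phi>0$. The choice $\phi=1$ shows that $H\in L^2(\mathrm{d}\mu_t\d t)$, and the case $\phi\geq0$ follows by approximation. This proves~(ii).
\end{step}

\begin{step}[Strong convergence of the directors]
We use the time regularisation of Landes~\cite{Lan}. Extend $\omega_\star$ to $t<0$ by its initial value, which is Lipschitz, and set
\[
\omega^\lambda(t):=\lambda\int_{-\infty}^t\exp(-\lambda(t-t'))\,\omega_\star(t')\d t' .
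\]
Then $\partial_t\omega^\lambda=\lambda(\omega_\star-\omega^\lambda)$. As $\lambda\to\infty$, $\omega^\lambda\to\omega_\star$ uniformly and $\nabla\omega^\lambda\to\nabla\omega_\star$ in $L^2$. Testing~\eqref{eq:omega} with $v:=\omega_\eps-\omega^\lambda$ on $\T^n\times(0,T)$ gives
\[
\iint m\nabla\omega_\eps:\nabla v=\iint m|\nabla\omega_\eps|^2\omega_\eps\cdot v-\iint m\,v\cdot\partial_tv-\lambda\iint m\,v\cdot(\omega_\star-\omega^\lambda).
\]
As $\eps\to0$, the last term tends to $-\lambda\iint m_\star|\omega_\star-\omega^\lambda|^2\leq0$. The first term on the right is at most $C\|v\|_\infty$. In the second, we use~\eqref{eq:split} with $s=s_0$ and integrate by parts in time in the part containing $M_s$. Since $\iint\sqrt W|\partial_tu|\leq C$, this term is at most $C\|v\|_\infty+o(1)$. Hence
\[
\limsup_{\eps\to0}\iint m|\nabla\omega_\eps|^2\leq\iint m_\star\nabla\omega_\star:\nabla\omega^\lambda+C\|\omega_\star-\omega^\lambda\|_\infty .
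\]
Letting $\lambda\to\infty$, we see that the weak convergence $\rho_\eps\nabla\omega_\eps\rightharpoonup\rho_\star\nabla\omega_\star$ is strong. Therefore $\nabla\omega_\eps\to\nabla\omega_\star$ in $L^2$.
\end{step}

\begin{step}[The limiting equation]
Test~\eqref{eq:omega} with $\eta$. By Step~3, only the term with the time derivative needs attention. For $s\leq s_0$, \eqref{eq:split} gives
\[
\iint m\,\partial_t\omega_\eps\cdot\eta=-\iint\big(M_s(\rho)\,\omega_\eps\cdot\partial_t\eta+\omega_\eps\cdot\eta\;\partial_tM_s(\rho)\big)+\iint\ell_s(\rho)\,\partial_t\omega_\eps\cdot\eta .
\]
For fixed $s$, $M_s(\rho)\to m_\star$ in $L^1$ and $\partial_tM_s(\rho)$ is bounded in $L^1$. So $\partial_tM_s(\rho)\rightharpoonup^*\partial_tm_\star$ as measures. Since $\omega_\eps$ converges \emph{uniformly}, the first integral on the right passes to the limit. By Lemma~\ref{lem:wells}, the last one is bounded by
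\[
C_\eta\Big(\iint_{\{\dw\leq s\}}\frac W\eps\Big)^{1/2}\Big(\iint\eps|\partial_tu|^2\Big)^{1/2}\leq C_\eta\sqrt s .
\]
Letting $\eps\to0$ and then $s\to0$, we obtain~\eqref{eq:weak}. This proves~(iii).
\end{step}

\begin{step}[Conclusion]
Suppose that $T_\star<\infty$ and that $\omega_\star$ is uniformly continuous on $\T^n\times[0,T_\star)$. Let $c$ be the constant of Proposition~\ref{prop:time}(a) for $T=T_\star+1$. Choose $r_0=1/l$ so small that $cr_0^2<\min\{1,T_\star\}$ and $\osc_{Q_{r_0}}\omega_\star\leq1/8$ for all cylinders before time $T_\star$. By uniform convergence, Proposition~\ref{prop:time}(a) applies with $t'=T_\star-cr_0^2/2$ for all large $j$. It gives $t_{\eps_j}(r_0)\geq T_\star+cr_0^2/2$, which contradicts the definition of $T_\star$.\qedhere
\end{step}
\end{proof}

\end{document}
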